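# Polynomial-time sampling of four-dimensional lattice Yang–Mills theory at weak coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of drawing gauge fields from Wilson's $SU(n)$ measure on a four-dimensional lattice torus of dyadic side length $L$. When the inverse coupling $\beta$ exceeds a constant multiple of $\log L$, a Langevin-type algorithm is shown to sample this measure within total variation distance $\varepsilon$, and to compute its partition function within relative error $\varepsilon$. The cost is polynomial in $L$, $\beta$ and $1/\varepsilon$, for every $\varepsilon\ge e^{-c\beta}$. The logarithmic order of $\beta$ is the one predicted for the continuum limit. The proof replaces each step of a block renormalisation group by a log-concave integral, and shows by a constrained chessboard estimate that this changes the measure only on an event of exponentially small probability.

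## 1. Introduction

Non-perturbative calculations in the theory of strong interactions rest largely on Monte Carlo integration over lattice gauge fields [7, 27]. A gauge field assigns a matrix $U_e\in G=SU(n)$, $n\ge2$, to each link $e$ of the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^4$. Its law is the *Wilson measure*

$$dP(U)=Z^{-1}e^{-\beta W(U)}dU,\qquad W(U)=\sum_p \operatorname{Re}\operatorname{tr}(1-U_p)=\frac12\sum_p|1-U_p|^2. \tag{1}$$

Here $dU$ is normalised Haar measure and $U_p$ is the product of the links around the plaquette $p$.

To approach the continuum one must send $L$ and $\beta$ to infinity together, and perturbation theory prescribes $\beta\approx\frac{11n}{12\pi^2}\log L$ in a box of fixed physical size. Markov chains are observed to slow down severely in this limit [23]. The measure has of order $L^4$ variables, its potential is not convex, and its minimisers form a singular variety. The methods that prove rapid mixing for small $\beta$ do not apply. In this work we show that polynomial-time sampling is nevertheless possible once $\beta\ge C_0\log L$.

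### 1.1 Basic setting and contributions

We count arithmetic operations on real numbers, evaluations of fixed smooth functions of boundedly many variables, and draws of Gaussian or Haar variables.

**Theorem 1.1.** *For each $n\ge2$ there are $C_0,c_0,L_0,b_0>0$ with the following property. Let $L\ge L_0$ be a power of two, let $\beta\ge C_0\log L$, and let $e^{-c_0\beta}\le\varepsilon\le1/2$. Then a randomised algorithm of cost $O((L\beta/\varepsilon)^{b_0})$ returns*

**i)** *a gauge field whose law is within $\varepsilon$ of $P$ in total variation;*

**ii)** *a number $\hat Z$ such that $|\hat Z/Z-1|\le\varepsilon$ with probability at least $3/4$.*

In particular, Wilson loop expectations can be computed to additive precision $\varepsilon$ in polynomial time. To our knowledge this is the first polynomial-time guarantee for a non-abelian continuous gauge group in four dimensions with $\beta\to\infty$ logarithmically in $L$.

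The theorem has limits. The constant $C_0$ is far larger than the perturbative one, so the regime corresponds to a shrinking physical volume and says nothing about confinement. The exponent $b_0$ is large. We make no claim about the usual heat-bath or hybrid Monte Carlo chains.

The proof has three parts.

- We write the field as a coarse field of bounded dimension plus $O(\log L)$ layers of fluctuations, and modify the potential where a fluctuation is large. Each layer is then strongly log-concave given the coarser ones, provided that the effective actions stay close to quadratic.
- The modification destroys gauge invariance, on which this closeness depends. We recover the Ward identities at each scale, up to exponentially small errors, by comparison with the unmodified measure.
- We show that $P$ rarely produces a large field at any scale, by a chessboard estimate that preserves the small-field conditions at all finer scales.

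### 1.2 Discussion of related literature

#### 1.2.1 Mixing times for gauge theories

For small $\beta$, Shen, Zhu and Zhu [24] proved Poincaré and log-Sobolev inequalities in every dimension. Piazza and Shen [22] obtained a log-Sobolev inequality in two dimensions for each fixed $\beta$. For gauge group $\mathbb Z_2$ and large $\beta$, local dynamics on the torus mix exponentially slowly [18, 25]. The low-temperature algorithms of [16] concern discrete spins with finitely many ground states. At weak coupling, Chatterjee [6] computed the leading term of the free energy, which determines $Z$ up to a factor $e^{o(L^4)}$.

#### 1.2.2 Renormalisation group methods

Block fields and constrained minimisers for gauge theories are due to Bałaban [2], who used them to prove ultraviolet stability in four dimensions [3]. For the scalar case see Gawędzki and Kupiainen [12]. We use Bałaban's linear averaging operator and the general design of these works, but none of their estimates. The present state of the existence problem, including a recently announced candidate solution, is discussed in [9]. Chessboard estimates come from [11], and reflection positivity for (1) from [21].

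#### 1.2.3 Multiscale sampling and convexification

Multiscale algorithms for lattice fields were proposed in [10, 13, 17]. Sampling from coarse to fine through well-conditioned conditional laws is the idea of [19]; see [14] for guarantees that assume conditional log-concavity. For other multiscale proofs of functional inequalities see [4]. Convexifying a measure outside a set of high probability is a device used by Bourgade, Erdős and Yau [5] for log-gases, and by Nickl and Wang [20] to obtain polynomial-time Langevin algorithms for posterior measures. We apply it once at each scale.

### 1.3 Notations and conventions

We write $\mathfrak g=\mathfrak{su}(n)$ and $|\cdot|$ for the Frobenius norm. For a $\mathfrak g$-valued field $A$, $|A|$ is the vector $(|A_e|)_e$, with norms $\|A\|_2$ and $\|A\|_\infty$. The lattice exterior derivative is $d$, and $F(U)=\max_p|1-U_p|$.

Gauge transformations act by $U^g(x,x')=g(x)^{-1}U(x,x')g(x')$. *Lattice symmetries* are generated by translations, reflections and permutations of coordinates. A function is *Ad-invariant* if it is unchanged when all its $\mathfrak g$-valued arguments are conjugated by one element of $G$. Since $\mathfrak g$ is compact and simple, such a function has zero gradient at $0$, and its Hessian there is a scalar matrix times the inner product of $\mathfrak g$.

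For an array $T$ whose indices sit at lattice points, put

$$\|T\|=\max_r\max_{i_r}\sum_{(i_q)_{q\ne r}}\big(1+\operatorname{diam}\{i_1,\dots,i_m\}\big)^4\,|T(i_1,\dots,i_m)|.$$

This norm is submultiplicative under contraction of one index. For matrices it dominates the $\ell^2$ and $\ell^\infty$ operator norms. For a function or map $f$ on a box, $\|D^mf\|$ is the norm of the array of *suprema* of its $m$-th partial derivatives, and $\|D^mf(0)\|$ is the norm of the array at the origin. When two consecutive lattices occur together, distances are measured on the coarser one.

Constants $C,c$ depend only on $n$, and $C_M,c_M$ also on the block size $M$. Constants $C_*,c_*$ may depend on all parameters in Condition 2.3 except $C_0$. None depends on $L$, $\beta$ or the scale. A quantity is *negligible* if it is at most $L^{C_*}e^{-c_*\beta}$. For large $C_0$, such a quantity is below both $1/\beta$ and $e^{-c_*\beta/2}$.

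## 2. Main results for the Wilson measure

### 2.1 Multiscale coordinates

#### 2.1.1 Block fields

Divide $\mathbb T_N$ into blocks of side $M$, indexed by $y\in\mathbb T_{N/M}$. The *face* of a coarse link $b=(y,\mu)$ consists of the $M^3$ links joining its two blocks. Define

$$(QA)_b=M^{-4}\sum_{x\in\text{block }y}\ \sum_{i=0}^{M-1}A(x+ie_\mu,\mu)=(Q^-A)_b+\operatorname*{avg}_{e\in\text{face }b}A_e+(Q^+A)_b,$$

where $Q^-$ and $Q^+$ collect the links inside the first and the second block.

Let $\mathcal X$ be the space of real functions on the links inside a block and in its four forward faces that satisfy two conditions. The divergence formed with the inside links vanishes, and the sum over each face vanishes. Given $\eta=(\eta_y)$ with $\eta_y\in\mathcal X\otimes\mathfrak g$, and a coarse gauge field $V$, define $U(\eta,V)$ by

$$U_e=e^{\eta_e}\ \text{ inside blocks},\qquad U_e=e^{\eta_e}\,e^{-(Q^-\eta)_b}\,V_b\,e^{-(Q^+\eta)_b}\ \text{ on the face of }b.$$

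In each block we *mark* the corner that is lowest in direction $\mu$ if $y_\mu$ is even, and highest if $y_\mu$ is odd. This choice is preserved by reflections in block boundaries.

**Lemma 2.1.** *Every $U$ with $F(U)\le c_M$ is uniquely of the form $U(\eta,V)^g$, with $\eta$ near zero and $g=1$ at the marked sites. Moreover $\|\eta\|_\infty+F(V)\le C_MF(U)$, and the bound for $\eta$ on a face involves only plaquettes in its two blocks. In these coordinates*

$$dU=J(\eta)\,d\eta\,dV\,dg,\qquad J(\eta)=\prod_y \mathsf j(\eta_y),$$

*with $\mathsf j$ smooth, positive and Ad-invariant.*

The proof is in Appendix B. We call $V$ the *block field* of $U$. Iterating gives $V_0=U,V_1,V_2,\dots$ on tori of side $N_k=L/M^k$, as long as the plaquettes stay small. The map $U\mapsto V$ is gauge covariant. Up to gauge transformations of $V$, it commutes with the lattice symmetries that preserve the blocks.

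Write the linearisation of $\log U(\eta,e^B)$ as $\Pi\eta+\Pi'B$, so that $Q\Pi=0$ and $Q\Pi'=1$. Solving a Neumann problem in each block decomposes every $A$ uniquely as

$$A=\Pi\,\eta(A)+\Pi'QA+d\varphi(A),$$

where $\varphi(A)$ has zero block averages. The maps $\eta(\cdot)$ and $\varphi(\cdot)$ have finite range. If $dA$ vanishes on two adjacent blocks and between them, so does $\eta(A)$. Hence $\eta(A)$ is a finite-range linear function of $dA$.

#### 2.1.2 The free field

On $\mathbb Z^4$ set $H_0=d^*d$ and $\langle B,H_{k+1}B\rangle=\min\{\langle A,H_kA\rangle:QA=B\}$, the minimum being taken at each momentum. We write $\widehat H$ for the Fourier symbol of $H$.

**Lemma 2.2.** *There are minimisers $A=h_kB$, given by real kernels covariant under block translations, such that the following hold uniformly in $k$ and $M$.*

**i)** *$c\,d^*d\le H_k\le C\,d^*d$, and each derivative of $\widehat H_k$ is bounded.*

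**ii)** *With $u(e,b)=(1+|e/M-b|)^{-20}$ and $\nabla$ the lattice gradient in $e$,*

$$|h_k(e,b)|+M|\nabla h_k(e,b)|\le CM^{-1}u(e,b). \tag{2}$$

**iii)** *If $|\partial^\alpha\widehat E(p)|\le C_\alpha M^{|\alpha|}(|p|+1/M)^4$ on $[-\pi,\pi]^4$ for all $\alpha$, then $\|h_k^*Eh_k\|\le CM^{-2}$.*

The proof in Appendix B gives explicit formulae. On tori we use the periodised kernels.

The operator $\Gamma_k=\Pi^*H_k\Pi$ has a smooth symbol, and $c_M\le\Gamma_k\le C_M$. Let $\Sigma_k$ be the convolution operator whose symbol is the Cholesky factor of $\widehat\Gamma_k^{-1}$. Then $\Sigma_k^*\Gamma_k\Sigma_k=1$, and $\|\Sigma_k^{\pm1}\|\le C_M$.

Since $H_{k+1}d=0$, we have $dh_kd=0$. So $\eta(h_kB)$ is unchanged when a gradient is subtracted from the periodic lift of $B$. In an axial gauge that lift is at most $C(1+r)\|dB\|_\infty$ at distance $r$ from the origin of the gauge. Therefore

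$$\|\eta(h_kB)\|_\infty\le C_M\|dB\|_\infty. \tag{3}$$

#### 2.1.3 The convexified potential

For small $\xi,B$ put $\eta=\eta(h_kB)+\Sigma_k\xi$, and define

$$\exp\Psi_k(\xi,B)=U(\eta,e^B)^{\exp\varphi(h_kB)},\qquad J_k(\xi,B)=|\det\Sigma_k|\,J(\eta).$$

These maps are covariant under translations and Ad, and $\Psi_k(0,0)=0$. Their derivatives satisfy $\|D^m\Psi_k\|+\|D^m\log J_k\|\le C_M$ for $1\le m\le5$. The linearisation $A=h_kB+\Pi\Sigma_k\xi$ of $\Psi_k$ satisfies

$$\langle A,H_kA\rangle=\|\xi\|_2^2+\langle B,H_{k+1}B\rangle. \tag{4}$$

By (2), for large $M$ and small arguments,

$$\|\Psi_k(\xi,B)\|_\infty\le\tfrac18\|B\|_\infty+C_M\|\xi\|_\infty. \tag{5}$$

Let $\tau$ act on each $\mathfrak g$-valued component by $\xi_i\mapsto\chi(|\xi_i|/\rho)\xi_i$. Here $0\le\chi\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond $2$. We take $\rho=c_M\delta$ so small that $\|\Psi_k(\tau\xi,B)\|_\infty\le\delta$ whenever $\|B\|_\infty\le\delta$.

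For such $B$ on $\mathbb T_{N_k}$ and arbitrary $\boldsymbol\xi=(\xi_0,\dots,\xi_{k-1})$, set $A_k=B$ and $A_j=\Psi_j(\tau\xi_j,A_{j+1})$. Define

$$\Phi_k(\boldsymbol\xi;B)=W(e^{A_0})+\sum_{j<k}\Big[\tfrac12\|\xi_j\|_2^2-\tfrac12\|\tau\xi_j\|_2^2-\beta^{-1}\log J_j(\tau\xi_j,A_{j+1})\Big],$$

$$e^{-\beta S_k(B)}=\int e^{-\beta\Phi_k(\boldsymbol\xi;B)}d\boldsymbol\xi,\qquad d\pi^k_B=e^{\beta S_k(B)-\beta\Phi_k(\boldsymbol\xi;B)}d\boldsymbol\xi .$$

In particular $S_0(A)=W(e^A)$.

### 2.2 Polynomial time guarantees

**Condition 2.3.** The following parameters are fixed in this order, each depending only on $n$ and its predecessors: a large power of two $M$; small numbers $\delta,\delta_1,\delta_2$; a large power of two $N_*=L_0$; a large $\Lambda$; small numbers $s,\mathsf m_0$; and a large $C_0$. We assume $\beta\ge C_0\log L$, and define $K$ by $N_*\le N_K<MN_*$.

#### 2.2.1 Description of the algorithm

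On the coarsest torus let $\mathbb B=\{\|B\|_\infty\le\delta_2\}$. We write $dB$ for Haar measure in exponential coordinates. Let $\mathsf m(V)$ be the Haar measure of $\{g:V^g\in\exp\mathbb B\}$, and put

$$w(B)=\frac{e^{-\beta(S_K(B)-S_K(0))}}{\max\{\mathsf m(e^B),\mathsf m_0\}},\qquad B\in\mathbb B.$$

The denominator corrects for the multiplicity with which a gauge orbit meets $\mathbb B$. Differentiating under the integral gives

$$S_K(B)-S_K(0)=\int_0^1\mathbb E_{\pi^K_{\sigma B}}\big\langle B,\nabla_B\Phi_K(\boldsymbol\xi;\sigma B)\big\rangle\,d\sigma. \tag{6}$$

Let $\Phi^\circ=\Phi_K-\frac12\|\boldsymbol\xi\|_2^2$. We sample $\pi_B^K$ by the Langevin chain with $\vartheta_0\sim N(0,\beta^{-1}I)$ and

$$\vartheta_{i+1}=e^{-\gamma}\vartheta_i-(1-e^{-\gamma})\nabla_{\boldsymbol\xi}\Phi^\circ(\vartheta_i;B)+\sqrt{(1-e^{-2\gamma})/\beta}\;\mathsf g_i, \tag{7}$$

where the $\mathsf g_i$ are independent standard Gaussian vectors.

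**Algorithm 1.**

1. Draw polynomially many Haar-distributed fields on $\mathbb T_{N_K}$. Give weight zero to those outside $\exp\mathbb B$.
2. For each remaining field $e^B$, estimate $w(B)$ by Monte Carlo averages, using (6) and (7).
3. Select one $B$ with probability proportional to the estimated weights, and run (7) for this $B$.
4. Form $A_0$ from the last iterate. Return $(e^{A_0})^g$ with $g$ Haar-distributed.

#### 2.2.2 Approximation and mixing bounds

Let $\tilde P$ be the law of $(e^{A_0})^g$ when $B$ has density proportional to $w$, $\boldsymbol\xi\sim\pi^K_B$, and $g$ is Haar-distributed. Theorem 1.1 will follow from the next two results.

**Theorem 2.4.** *Under Condition 2.3, the quantities $\|P-\tilde P\|_{TV}$ and*

$$\Big|1-Z^{-1}e^{-\beta S_K(0)}\int_{\mathbb B}w(B)\,dB\Big|$$

*are negligible.*

**Theorem 2.5.** *Under Condition 2.3, for all $B\in\mathbb B$ and all smooth $f$,*

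$$\operatorname{Var}_{\pi_B^K}f\le \beta^{-1}L^{C_*}\,\mathbb E_{\pi_B^K}\|\nabla f\|_2^2 .$$

## 3. General theory for convexified fluctuation integrals

This section treats a single layer. Let $\xi=(\xi_i)$ and $B=(B_b)$ be finite families of $\mathfrak g$-valued variables attached to the sites of a torus.

**Assumption 3.1.** The function $R(\xi,B)$ is defined for all $\xi$ and for $\|B\|_\infty\le\delta$. It is smooth with bounded derivatives, and invariant under translations and Ad. Moreover $\beta\ge\delta^{-4}$, and for some $\lambda\in[\delta,1/10]$,

$$\delta^{m-2}\|D^mR\|\le\lambda,\qquad 2\le m\le5 .$$

Let $\nu_B$ be the probability measure with density proportional to $\exp\{-\beta(\frac12\|\xi\|_2^2+R(\xi,B))\}$, and write its normalising constant as $e^{-\beta\mathcal F(B)}$.

**Proposition 3.2.** *Under Assumption 3.1 the following hold.*

**i)** *$\nu_B$ has Poincaré constant at most $2/\beta$. There are random variables $\xi(B)\sim\nu_B$, smooth in $B$, such that $\|D\xi\|\le2\lambda$ and*

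$$|\xi(B)|\le\mathsf aX+\mathsf b|B|\quad\text{entrywise}.$$

*Here the $X_i\ge0$ are independent, do not depend on $B$, and satisfy $\mathbb Ee^{c\beta X_i^2}\le2$. The matrices $\mathsf a,\mathsf b$ are non-negative and translation invariant, with $\|\mathsf a\|\le C$ and $\|\mathsf b\|\le C\lambda$.*

**ii)** *$\delta^3\|D^5\mathcal F\|\le\delta^3\|D_B^5R\|+C\lambda^2$, and $\delta^{m-2}\|D^m\mathcal F(0)-D^m_BR(0)\|\le C\lambda^2$ for $m=3,4$.*

**iii)** *$\|D^2\mathcal F(0)-D_B^2R(0)\|\le C\|D_\xi D_BR(0)\|^2+C\delta^{-2}\beta^{-1}$.*

*Proof.* The potential has Hessian at least $\beta/2$, so the Poincaré inequality is the Bakry–Émery criterion [1]. For the rest we use a dynamical representation, in the manner of Helffer and Sjöstrand [15].

Let $\zeta_i$ be independent stationary solutions of $d\zeta=-\zeta\,dt+\sqrt{2/\beta}\,d\mathsf w$, where $\mathsf w$ is Brownian motion in $\mathfrak g$. Consider

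$$\xi(t)=\zeta(t)-\int_0^\infty e^{-\sigma}\nabla_\xi R(\xi(t-\sigma),B)\,d\sigma,\qquad t\in\mathbb R. \tag{8}$$

This is a contraction for $\xi-\zeta$ in the space of bounded continuous paths. Its solution is smooth in $B$ by the implicit function theorem. It is the stationary Langevin diffusion for $\nu_B$, and we let $\xi(B)$ be its value at $t=0$.

Let $\mathsf K$ be the matrix of suprema of $|D^2R|$, so that $\|\mathsf K\|\le\lambda$. Differentiate (8) $m\le4$ times in $B$, and take suprema over $t$, $B$ and the noise. The resulting array $\mathsf X_m$ is bounded by $\mathsf K\mathsf X_m$ plus contractions of arrays $D^qR$, $q\le m+1$, with arrays $\mathsf X_j$, $j<m$. Induction gives

$$\|D\xi\|\le2\lambda,\qquad \|D^m\xi\|\le C\lambda\delta^{1-m}\quad(m\le4). \tag{9}$$

For a path put $[\zeta_i]=|\zeta_i(0)|+\int_0^\infty e^{-t/2}|\zeta_i(-t)|\,dt$, and set $X_i=[\zeta_i]$. Jensen's inequality gives the exponential moment. The convolution in (8) increases $[\,\cdot\,]$ by a factor of at most $3$, and $DR(0)=0$. Hence $[\xi]\le X+3\mathsf K[\xi]+9\mathsf K|B|$. Inverting $1-3\mathsf K$ proves i).

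Next, $D\mathcal F(B)=\mathbb E\,D_BR(\xi(B),B)$. Differentiate this $m-1$ times. The term in which no derivative falls on $\xi$ is $\mathbb E\,D_B^mR(\xi(B),B)$. By (9), all other terms have norm at most $C\lambda^2\delta^{2-m}$. This proves ii) for $m=5$. At $B=0$ we have $\mathbb E|\xi_i|^2\le C/\beta$. Replacing $\xi(0)$ by $0$ therefore costs $C\beta^{-1/2}\|D^{m+1}R\|\le C\lambda^2\delta^{2-m}$, which proves ii) for $m=3,4$.

For iii), Ad-invariance gives $\mathbb E\xi(0)=0$. By Taylor's formula, $\mathbb E\,D_B^2R(\xi(0),0)$ differs from $D_B^2R(0)$ by at most $C\|D^4R\|/\beta$. The remaining term is $\mathbb E[D_BD_\xi R\cdot D\xi]$. Let $\mathsf k$ and $\mathsf u$ be the matrices of $L^2$ norms of the random entries of $D_\xi D_BR(\xi(0),0)$ and $D\xi(0)$. Then

$$\|\mathsf k\|\le\|D_\xi D_BR(0)\|+C\delta^{-1}\beta^{-1/2}.$$

Differentiating (8) and using stationarity gives $\mathsf u\le\mathsf K\mathsf u+\mathsf k$. By the Cauchy–Schwarz inequality, the remaining term has norm at most $2\|\mathsf k\|^2$. ∎

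## 4. Proofs for the Wilson measure

For numbers $z_k$ to be chosen, put $R_k(\xi,B)=R_k^\circ(\tau\xi,B)$, where

$$R^\circ_k(\xi,B)=S_k(\Psi_k(\xi,B))-\beta^{-1}\log J_k(\xi,B)-\tfrac12\|\xi\|_2^2-\tfrac{z_k}2\langle B,H_{k+1}B\rangle .$$

In the notation of Section 3, Fubini's theorem gives

$$S_{k+1}(B)=\tfrac{z_k}2\langle B,H_{k+1}B\rangle+\mathcal F_k(B). \tag{10}$$

Under $\pi^k_B$, the law of $\xi_j$ given the coarser layers is the measure $\nu_{A_{j+1}}$ associated with $R_j$.

For a translation invariant kernel $E$, let $a(E)=\sum_xx_2^2\,E((0,1),(x,1))$, where $|x_2|$ is the distance from $0$ on the circle. By Lemma 2.2 i), $|a(H_k)|\ge c$ when $N_*$ is large. Finally, set

$$r_k=\delta\|D^3S_k(0)\|+\delta^2\|D^4S_k(0)\|+\delta^3\|D^5S_k\|.$$

**Proposition 4.1.** *For all $k\le K$ we have $D^2S_k(0)=z_kH_k+E_k$, where*

$$a(E_k)=0,\qquad\|E_k\|\le C_*/\beta,\qquad|z_k-1|\le C_*k/\beta,\qquad r_k\le C_M\delta .$$

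*For $k<K$, the function $R_k$ satisfies Assumption 3.1 with $\lambda=C_M\delta$.*

The proof is an induction on $k$, which uses the comparison that we establish first.

### 4.1 Comparison with the Wilson measure

In this subsection, suppose that the last assertion of Proposition 4.1 holds for $R_0,\dots,R_{k-1}$. Realise $\pi^k_B$ by Proposition 3.2 i), with independent noise in each layer. Then (2) and the bounds on $\Psi_j$ give

$$|A_j|\le\mathsf b_j|A_{j+1}|+\mathsf a_jX_j,\qquad\|\xi_j\|_\infty\le\|A_{j+1}\|_\infty+C\|X_j\|_\infty. \tag{11}$$

The matrices $\mathsf b_j,\mathsf a_j$ are non-negative and covariant under block translations. Their row sums are at most $1/4$ and $C_M$ respectively. Define

$$\mathcal G_k=\{U:F(V_j)\le\delta_1\text{ for all }j<k\},\qquad \mathcal N=\{\boldsymbol\xi:\|\xi_j\|_\infty\le\rho,\ F(e^{A_j})\le\delta_1\text{ for all }j<k\}.$$

**Lemma 4.2.** *For $\|B\|_\infty\le\delta_2$, the probability $\pi^k_B(\mathcal N^c)$ is negligible. If $f\ge0$ is gauge invariant and $\psi\ge0$ is supported in $\exp\{\|B\|_\infty\le\delta_2\}$, then*

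$$\int_{\mathcal G_k}f(U)\psi(V_k)e^{-\beta W(U)}dU=\int\psi(e^B)\,e^{-\beta S_k(B)}\,\mathbb E_{\pi_B^k}\big[f(e^{A_0})1_{\mathcal N}\big]\,dB. \tag{12}$$

*On $\mathcal N$, the $j$-th block field of $e^{A_0}$ is gauge equivalent to $e^{A_j}$.*

*Proof.* Outside an event of negligible probability, all components of all $X_j$ are at most $\delta_2$. Then (11) bounds every $A_j$ and $\xi_j$ by $C_M\delta_2$. This implies $\mathcal N$ if $\delta_2$ is small.

By Lemma 2.1, the image of $1_{\mathcal G_j}fe^{-\beta W}dU$ under $U\mapsto V_j$ has a gauge invariant density $\varrho_j$, and

$$\varrho_{j+1}(V)=\int1\{F(U(\eta,V))\le\delta_1\}\,\varrho_j(U(\eta,V))\,J(\eta)\,d\eta .$$

Start with $j=k-1$ and $V=e^B$. Substitute $\eta=\eta(h_jA_{j+1})+\Sigma_j\xi_j$, replace $U(\eta,V)$ by the gauge equivalent field $\exp\Psi_j(\xi_j,A_{j+1})$, and continue downwards.

It remains to check that the integrand is supported where $\tau\xi_j=\xi_j$. On its support, Lemma 2.1 gives $\|\eta\|_\infty\le C_M\delta_1$ and $\|dA_{j+1}\|_\infty\le C_M\delta_1+C\|A_{j+1}\|_\infty^2$. By (3),

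$$\|\xi_j\|_\infty\le C_M(\delta_1+\|A_{j+1}\|^2_\infty).$$

Together with (5), this shows inductively that all $A_j$ and $\xi_j$ are bounded by $C_M\delta_1\le\rho$. ∎

For $f=1$ we obtain $\varrho_k(e^B)=e^{-\beta S_k(B)}\pi_B^k(\mathcal N)$. The left side is invariant under gauge transformations and lattice symmetries, and $S_k$ is continuous. Consequently

$$|S_k(B)-S_k(B')|\ \text{ is negligible} \tag{13}$$

whenever $\|B\|_\infty,\|B'\|_\infty<\delta_2$ and $e^B,e^{B'}$ are related by such a transformation. The bound is derived afresh at each scale, so violations of the symmetries are never propagated through the iteration.

### 4.2 Proof of Proposition 4.1

For $k=0$ we have $z_0=1$, $E_0=0$ and $r_0\le C\delta$. Assume the bounds at scale $k<K$, and the last assertion at all smaller scales. We may assume $r_k\le1$. Since $k\le\log L$, the numbers $|z_k-1|$, $\|E_k\|$ and $1/\beta$ are at most $\delta$ when $C_0$ is large. Write $h=h_k$, and let $h^*T$ denote the pull-back of a multilinear form $T$ by $h$.

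**Step 1: convexity.** By Taylor's formula, $\delta^{m-2}\|D^mS_k\|\le3r_k$ for $m=3,4,5$. Also $\|D^2S_k\|\le C$, and the first derivatives of $S_k$ are at most $C\delta$. By (4), up to an error of norm $C_M/\beta$,

$$D^2R_k^\circ(0)=(z_k-1)I_\xi+D\Psi_k(0)^*E_k\,D\Psi_k(0). \tag{14}$$

The chain rule now gives $\delta^{m-2}\|D^mR_k^\circ\|\le C_M(r_k+\delta)$ for $2\le m\le5$. The first derivatives of $R_k^\circ$ are at most $C_M\delta(r_k+\delta)$. Since $|D^j\tau|\le C\rho^{1-j}$, Assumption 3.1 holds for $R_k$ with $\lambda=C_M(r_k+\delta)$.

**Step 2: Ward identities.** Let $\phi$ be a unit vector of $\mathfrak g$ placed at a site $x$. Let $a_2,\dots,a_m$ be unit vectors placed on single links, with $m\le4$. For $A=\sum_i\sigma_ia_i$ consider the function

$$(\sigma_1,\dots,\sigma_m)\mapsto S_k\big(\log (e^A)^{\exp\sigma_1\phi}\big)-S_k(A).$$

On a fixed neighbourhood of zero it is negligible by (13), and bounded in $C^5$. By interpolation, its derivatives of order at most four at zero are negligible.

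Its mixed derivative $\partial_{\sigma_1}\cdots\partial_{\sigma_m}$ at zero is $D^mS_k(0)[d\phi,a_2,\dots,a_m]$ plus terms involving $D^jS_k(0)$, $j<m$. In each of these terms, one argument is a bounded vector on a link at $x$, and it vanishes unless the $a_i$ that it replaces lie on that link. Thus $E_kd$ is negligible. For $m=3,4$, the array $D^mS_k(0)[d\,\cdot,\cdot,\dots]$ has norm at most

$$C\sum_{j<m}\|D^jS_k(0)\|+1\le C\delta^{3-m}. \tag{15}$$

Likewise, $E_k$ is invariant under the lattice symmetries up to a negligible error.

**Step 3: orders three to five.** By (2), the sum of $|h(e,b)|$ over $e$ is at most $CM^3$ and the sum over $b$ is at most $C/M$, also with the weight $(1+|e/M-b|)^4$. So a symmetric five-index array satisfies $\|h^*T\|\le CM^{3-4}\|T\|$.

For $T=D^mS_k(0)$ with $m=3,4$ we use (15). Fix a link $e$ starting at $x_0$, and a coarse link $b$. Let $\phi_{e,b}(x)$ be the linear function $\sum_\mu h((x_0,\mu),b)(x-x_0)_\mu$, cut off smoothly at distance $M$ from $x_0$. Write $h(\cdot,b)=d\phi_{e,b}+q_{e,b}$. By (2),

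$$|\phi_{e,b}|\le Cu(e,b),\qquad|q_{e,b}(e')|\le CM^{-2}\big(1+\min\{|e-e'|,M\}\big)\big(u(e,b)+u(e',b)\big).$$

In the sum

$$h^*T(b_1,\dots,b_m)=\sum_{e_1,\dots,e_m}T(e_1,\dots,e_m)\prod_ih(e_i,b_i),$$

insert this decomposition, with $e=e_1$, in the second and third factors. By (15), the terms containing $d\phi$ contribute at most $C_M\delta^{3-m}$ to the norm. For the remaining term, let $\Delta=\operatorname{diam}\{e_i\}$ and note that

$$(1+\min\{\Delta,M\})^2(1+\Delta/M)^4\le C(1+\Delta)^4.$$

That term therefore contributes at most $CM^3M^{-4}M^{3-m}\|T\|\le C\|T\|/M$.

We have $\|D_B\Psi_k-h\|\le C_M\delta$. By the chain rule, $D_B^mR_k$ therefore differs from $h^*D^mS_k$ by at most $C_M\delta^{3-m}$ in norm, for $m=3,4,5$. Proposition 3.2 ii) and (10) give

$$r_{k+1}\le(C/M)\,r_k+C_M\delta+C_M(r_k+\delta)^2 .$$

Choose $M$ with $C/M\le1/4$, and then $\delta$ small. A bound $r_k\le C_M\delta$ with a sufficiently large constant is then preserved.

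**Step 4: order two.** We claim that

$$\|h^*E_kh\|\le CM^{-2}\|E_k\|+1/\beta. \tag{16}$$

The last term absorbs negligible errors. We may therefore average $E_k$ over the lattice symmetries and omit such errors below. By homogeneity, take $\|E_k\|=1$.

Split $E_k=E'+E''$, where $E'$ couples the links whose midpoints are within distance $M$. By (2) and the weight in the norm, $\|h^*E''h\|\le CM^2M^{-4}$.

Lift $E'$ to $\mathbb Z^4$, and form its symbol with respect to link midpoints. This changes the symbol only by smooth phases. By symmetry,

$$\widehat E'_{\mu\nu}(p)=(\alpha_0+\alpha_1|p|^2+\alpha_2p_\mu^2)\delta_{\mu\nu}+\alpha_3p_\mu p_\nu+O(|p|^4).$$

The identity $E_kd=0$ gives $\sum_\nu\widehat E'_{1\nu}(p)\sin(p_\nu/2)=O(M^{-4}|p|)$ at momenta of the torus. Put $\kappa=2\pi/M$, and take $p=(\kappa,0,0,0)$, $(2\kappa,0,0,0)$ and $(\kappa,\kappa,0,0)$. This shows that

$$\alpha_0+(\alpha_1+\alpha_2+\alpha_3)\kappa^2,\qquad\alpha_0+4(\alpha_1+\alpha_2+\alpha_3)\kappa^2,\qquad\alpha_0+(2\alpha_1+\alpha_2+2\alpha_3)\kappa^2$$

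are all $O(M^{-4})$. Also $\alpha_1=O(M^{-2})$, because $a(E_k)=0$. Hence $\alpha_0=O(M^{-4})$ and $\alpha_1,\alpha_2,\alpha_3=O(M^{-2})$. Derivatives of $\widehat E'$ of order $j\ge4$ are $O(M^{j-4})$. So Lemma 2.2 iii) applies, and (16) follows.

By (10), (14), (16) and Proposition 3.2 iii), we have $D^2S_{k+1}(0)=z_kH_{k+1}+\tilde E$ with

$$\|\tilde E\|\le CM^{-2}\|E_k\|+C_M\|E_k\|^2+C_*/\beta .$$

Put $z_{k+1}=z_k+a(\tilde E)/a(H_{k+1})$ and $E_{k+1}=\tilde E-(z_{k+1}-z_k)H_{k+1}$. Then $a(E_{k+1})=0$, and for large $M$ and small $\delta$,

$$\|E_{k+1}\|+|z_{k+1}-z_k|\le C\|\tilde E\|\le\tfrac12\|E_k\|+C_*/\beta.$$

This closes the induction. ∎

### 4.3 Large fields

We now show that the restriction in (12) discards little mass.

The *children* of a link $b$ of scale $j+1$ are the scale-$j$ links of its face. Using the coordinates $\eta$ of $V_j$, define

$$v(b)=\operatorname*{avg}_{e\text{ child of }b}|e^{\eta_e}-1|^2,\qquad T(b)=v(b)+\operatorname*{avg}_{e\text{ child of }b}T(e),$$

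with $T=0$ at scale $0$. Both quantities are gauge invariant. Let $t=\Lambda s$. Let $\mathcal A_k$ be the event that $F(V_j)\le s$ and $T(b)\le t^2$ for all $j\le k$ and all links $b$ of scale $j$.

**Proposition 4.3.** *$P(\mathcal A_K^c)$ is negligible.*

#### 4.3.1 Trees of means

The *mean* of nearby elements $Y_i\in G$ is the nearby $Y$ with $\sum_i\log(Y_iY^{-1})=0$. It commutes with left and right multiplication and with inversion. By Lemma 2.1, $V_{j+1}(b)$ is the mean over the children $e=(x,x')$ of

$$\big(e^{(Q^-\eta)_b}g(x)\big)\,V_j(e)\,\big(e^{-(Q^+\eta)_b}g(x')\big)^{-1}.$$

The first bracket depends only on links inside the first block. The second is the mirror-image function of the second block.

Iterating, each link $b$ is the root of a tree of elements $Y_e\in G$. Each $Y_e$ is the mean of its children, and $v(e)$ is their mean squared distance from $Y_e$. The leaves have the form

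$$Y_e=\mathsf u_e\,U_e\,\mathsf u_e'^{-1}, \tag{17}$$

where $\mathsf u_e$ and $\mathsf u'_e$ are determined by the fine links inside the cubes at the two ends of $b$. Let $\bar Y_e$ be the ordinary matrix average of the leaves below $e$, and let $O(e)$ be their mean squared distance from $\bar Y_e$.

**Lemma 4.4.** *In such a tree, $|Y_b-\bar Y_b|+O(b)\le CT(b)$. Conversely, if $O(e)\le\gamma^2$ at all vertices, with $\gamma\le c_M$, then $T(b)\le8\gamma^2$.*

The constants do not depend on the height of the tree. The converse is a discrete form of a BMO estimate for quadratic backward equations; compare [26].

*Proof.* Write avg and $\operatorname{var}_e$ for the average and the variance over the children of $e$. The equation for the mean gives $|Y_e-\operatorname{avg}Y|\le Cv(e)$. Summing over the tree gives $|Y_b-\bar Y_b|\le CT(b)$. By unitarity, the mean squared distance of the leaves from $Y_b$ is $2\operatorname{Re}\operatorname{tr}Y_b^*(Y_b-\bar Y_b)$. This bounds $O(b)$.

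For the converse we use induction on the height. The children of $b$ lie within $C_M\gamma$ of one another, so $T(b)\le C_M\gamma^2$. Hence $\Delta_e=Y_e-\bar Y_e$ is at most $C_M\gamma^2$ throughout the tree, and it vanishes at the leaves.

Let $\sum'$ be the sum over inner vertices, each weighted by the fraction of leaves below it. Then $\sum'v(e)=T(b)$ and $\sum'\operatorname{var}_e\bar Y=O(b)$. Moreover

$${\sum}'\operatorname{var}_e\Delta={\sum}'\big(|\Delta_e|^2-|\operatorname{avg}\Delta|^2\big)-|\Delta_b|^2\le C_M\gamma^2\,T(b),$$

because $\Delta_e-\operatorname{avg}\Delta=Y_e-\operatorname{avg}Y$. Finally, $v(e)\le\operatorname{var}_eY+Cv(e)^2$, so $v(e)\le2\operatorname{var}_eY$. Therefore $T(b)\le4\gamma^2+C_M\gamma^2T(b)$, which proves the claim. ∎

#### 4.3.2 A chessboard estimate with constraints

Cut $\mathbb T_L$ into halves along two opposite hyperplanes that bisect links. Write each bisected link, oriented from the first half to the second, as $\alpha\alpha'^{-1}$ with independent Haar variables $\alpha,\alpha'$. Let $\mathbf x$ list the links of the first half and the $\alpha$. Let $\mathbf y$ list the mirror images of the links of the second half and the $\alpha'$. Denote the resulting field by $U[\mathbf x,\mathbf y]$.

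**Lemma 4.5.** *Suppose that $U[\mathbf x,\mathbf y]\in\mathcal E$ and $U[\mathbf x',\mathbf y]\in\mathcal E$ together imply $U[\mathbf x,\mathbf x']\in\mathcal E'$. Then $P(\mathcal E)^2\le P(\mathcal E')$.*

*Proof.* For a bisected plaquette, $|1-U_p|=|\gamma_p(\mathbf x)-\gamma_p(\mathbf y)|$, where $\gamma_p$ is the product along half of the plaquette. For matrices $\gamma,\gamma'$,

$$e^{-\beta|\gamma-\gamma'|^2/2}=\text{const}\int e^{-\beta|\gamma-z|^2}e^{-\beta|\gamma'-z|^2}dz .$$

Hence $e^{-\beta W}=\int f(\mathbf x,z)f(\mathbf y,z)\,dz$ for some $f\ge0$. Put

$$f_1(z)=\int f(\mathbf y,z)\,d\mathbf y,\qquad f_2(z)=\iint f(\mathbf x,z)f(\mathbf x',z)1_{\mathcal E'}(U[\mathbf x,\mathbf x'])\,d\mathbf x\,d\mathbf x'.$$

By hypothesis, $\int f(\mathbf x,z)1_{\mathcal E}(U[\mathbf x,\mathbf y])\,d\mathbf x\le f_2(z)^{1/2}$ for every $\mathbf y$. Therefore

$$ZP(\mathcal E)\le\int f_1f_2^{1/2}\,dz\le Z^{1/2}(ZP(\mathcal E'))^{1/2}.\qquad∎$$

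Fix $k\ge1$. On $\mathcal A_{k-1}$ the field $V_k$ is defined. If $\Lambda\ge C_M$, then $F(V_k)\le t$, and $T\le2t^2$ at scale $k$. If $\mathcal A_k$ fails, one of the following occurs at scale $k$:

(a) some plaquette has $|1-(V_k)_p|>s$;

(b) some link has $T(b)>t^2$.

Fix this plaquette or link, and let $\mathcal B$ be the intersection of $\mathcal A_{k-1}$ with the corresponding event. Tile the torus by *cells* of $2^4$ scale-$k$ sites, one of which contains the plaquette or link. There are $\mathfrak n=(N_k/2)^4$ cells, separated by hyperplanes that we call *walls*. A cell is *bad* if the reflected copy of (a) or (b) occurs in it.

Call $U$ *admissible* if, inside every cell, the fields $V_j$ with $j<k$ are defined and have all plaquettes within $s$ of $1$. For admissible $U$, the leaves (17), and hence $\bar Y_b$ and $O(b)$, are defined for all links of scales $j\le k$, including those that cross walls.

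**Lemma 4.6.** *Let $\mathcal B^*$ be the event that $U\in\mathcal G_k$ is admissible, every cell is bad, and $V_k=e^B$ with $\|B\|_\infty\le Ct$. Then $P(\mathcal B)\le C_*P(\mathcal B^*)^{1/\mathfrak n}$.*

*Proof.* We use the following terms at all scales $j\le k$.

- A link has *tolerance* $\gamma$ if $O(b)\le\gamma^2$. Then $\bar Y_b$ is within $\gamma$ of $G$.
- A link is *pinned* with tolerance $\gamma$ if also $|1-\bar Y_b|\le\gamma$.
- A plaquette has tolerance $\gamma$ if the product of the $\bar Y_b$ around it, from any starting point, is within $\gamma$ of $1$.

By Lemma 4.4, on $\mathcal B$ all links and plaquettes have tolerance $Ct$. In an axial gauge, the links of $V_k$ that touch the bad cell are within $Ct$ of $1$. Both $P$ and $\mathcal B$ are gauge invariant, and $V_k$ is covariant. At the cost of a factor $C_*$ in probability, we may therefore require these links to be pinned with tolerance $Ct$.

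We apply Lemma 4.5 repeatedly to events of the following form. The field is admissible, its links and plaquettes have prescribed tolerances, all cells in a given box are bad, and the scale-$k$ links touching the box are pinned. We always reflect in a wall that bounds the box and in the opposite wall, and keep the half containing the box.

Conditions inside that half are copied to the other half. For a link crossing one of the two walls, (17) gives the exact identity of leaves

$$Y_e[\mathbf x,\mathbf x']=Y_e[\mathbf x,\mathbf y]\;Y_e[\mathbf x',\mathbf y]^{-1}.$$

If the link has tolerance $\gamma$ in both fields on the right, it has tolerance $2\gamma$ on the left. Moreover $\bar Y_b[\mathbf x,\mathbf x']=\bar Y_b[\mathbf x,\mathbf y]\bar Y_b[\mathbf x',\mathbf y]^*+O(\gamma)$, so pinned links stay pinned with tolerance $C\gamma$.

A plaquette crossing the wall consists of two crossing links and one link on each side. Eliminating the link on the side of $\mathbf y$ from the two plaquette conditions shows that it has tolerance $C\gamma$ in $U[\mathbf x,\mathbf x']$. Thus one reflection doubles the box, and multiplies by $C$ the tolerances across the two walls used.

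We must check that these factors do not accumulate. Treat one direction at a time, with $\ell=N_k/2$ cells and walls labelled modulo $\ell$. Call a wall *used* if the tolerances across it have been increased in this round. Before step $i=0,\dots,\log_2\ell-1$, the box occupies $[0,2^i]$. We reflect in the walls $2^i$ and $2^i-\ell/2$, and keep the half $[2^i-\ell/2,2^i]$.

By induction, the used walls before step $i$ lie in $(0,2^i)$ or, for $i\ge1$, at $2^{i-1}-\ell/2$. The latter wall is outside the half that is kept, so the two reflecting walls are unused. The plaquette calculation involves only these walls and links transverse to the current direction, whose tolerances do not change in this round. Hence each direction costs a single factor $C$.

After $\log_2\mathfrak n$ reflections, every cell is bad, all tolerances are $Ct$, and all scale-$k$ links are pinned. Induction on $j$ and Lemma 4.4 show that $V_j$ is defined everywhere, with $|V_j(b)-\bar Y_b|\le Ct^2$ and $F(V_j)\le Ct\le\delta_1$. So the final event is contained in $\mathcal B^*$. ∎

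#### 4.3.3 Proof of Proposition 4.3

At scale $0$, apply Lemma 4.5 without constraints. Restricting all links to within $\beta^{-1/2}$ of $1$ gives $Z\ge\beta^{-CL^4}$. Hence $P(|1-U_p|>s)\le\beta^Ce^{-\beta s^2/2}$, and $P(\mathcal A_0^c)$ is negligible.

Let $k\ge1$, and take $s$ so small that $Ct\le\delta_2$. Restricting (12) to $\|B\|_\infty\le\beta^{-1/2}$ gives $Z\ge e^{-\beta S_k(0)}\beta^{-C_*\mathfrak n}$. For $\|B\|_\infty\le Ct$, Proposition 4.1 gives

$$S_k(B)-S_k(0)\ge c\|dB\|_2^2-\mathfrak n\,(C_Mt^3+C_*/\beta).$$

By (12) again,

$$P(\mathcal B^*)\le\beta^{C_*\mathfrak n}e^{C_M\beta t^3\mathfrak n}\sup_{\|B\|_\infty\le Ct}e^{-c\beta\|dB\|_2^2}\,\pi_B^k\big(\mathcal N\cap\{e^{A_0}\text{ admissible, every cell bad}\}\big). \tag{18}$$

In case (a), each cell contains a plaquette with $|(dB)_p|\ge s-Ct^2\ge s/2$. The supremum is then at most $e^{-c\beta s^2\mathfrak n}$.

Consider case (b). For the bad link $b$ of a cell, $T(b)$ is a sum over $j<k$ of averages of $v(e)$, taken over the descendants $e$ of scale $j+1$. By Lemma 2.1, $v(e)$ is at most $C_Ms^2$. It is also at most $C_M$ times the sum of $|A_j|^2$ over the links in the union of the two blocks of $e$.

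Fix an integer $r$, and take $\Lambda$ so large that the scales $j\ge k-r$ contribute at most $C_Mrs^2\le t^2/4$. Summing over the cells gives

$$\tfrac34\mathfrak nt^2\le\sum_{j<k-r}\langle w_j,|A_j|^2\rangle .$$

The weights $w_j\ge0$ are deterministic. They are periodic under translation by two cells, and each has mass at most $C_M$ per period.

By (11) and the Cauchy–Schwarz inequality,

$$|A_j|^2\le\tfrac12\mathsf b_j|A_{j+1}|^2+C_M\mathsf a_jX_j^2.$$

Substituting this inequality moves a weight to the next scale, keeps it periodic, and divides its mass by at least $8$. Repeating the substitution gives

$$\tfrac34\mathfrak nt^2\le C_M8^{-r}\mathfrak nt^2+\sum_{j<k}\langle w_j',X_j^2\rangle .$$

Each $w_j'$ is periodic with mass at most $C_M$ per period, so its entries are at most $C_M$. Choose $r$, depending only on $M$, with $C_M8^{-r}\le1/4$. By independence and Jensen's inequality,

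$$\mathbb E\exp\Big(c_M\beta\sum_{j<k}\langle w_j',X_j^2\rangle\Big)\le e^{C_Mk\mathfrak n}.$$

The supremum in (18) is thus at most $\exp\{-\mathfrak n(c_M\beta t^2-C_Mk)\}$.

In both cases the term $C_M\beta t^3$ in (18) is dominated once $s$ is small. Lemma 4.6 gives

$$P(\mathcal B)\le\exp\{-c_*\beta+C_*(k+\log\beta)\},$$

which is negligible because $k\le\log L$. A union bound over the scales, plaquettes and links completes the proof. ∎

### 4.4 Proofs of the main theorems

**Proof of Theorem 2.4.** Commuting elements of $SU(n)$ are simultaneously diagonalisable. So every flat field on $\mathbb T_{N_K}$ is gauge equivalent to a constant field $\exp(a_\mu/N_K)$ with $|a_\mu|\le C$. Choose $N_*$ with $C/N_*\le\delta_2/4$.

The side $N_K$ takes only finitely many values. By compactness, for small $s$ every $V$ with $F(V)\le s$ is gauge equivalent to some $e^B$ with $\|B\|_\infty\le\delta_2/2$. Hence $\mathsf m(V_K)\ge\mathsf m_0$ on $\mathcal A_K$, if $\mathsf m_0$ is small.

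Apply (12) with $k=K$ and $\psi=1_{\exp\mathbb B}/\max\{\mathsf m,\mathsf m_0\}$, and average the left side over gauge transformations. For gauge invariant $f\ge0$ this gives

$$Z\int_{\mathcal G_K}f\,\frac{\mathsf m(V_K)}{\max\{\mathsf m(V_K),\mathsf m_0\}}\,dP=e^{-\beta S_K(0)}\int_{\mathbb B}w(B)\,\mathbb E_{\pi_B^K}\big[f(e^{A_0})1_{\mathcal N}\big]\,dB .$$

The fraction lies in $[0,1]$, and equals $1$ on $\mathcal A_K\subset\mathcal G_K$. Both $P(\mathcal A_K^c)$ and $\pi_B^K(\mathcal N^c)$ are negligible. Taking $f=1$ gives the assertion about $Z$. Taking $0\le f\le1$ gives the total variation bound, since $P$ and $\tilde P$ are both gauge invariant. ∎

**Proof of Theorem 2.5.** Let $f_k=\mathbb E[f\mid\xi_k,\dots,\xi_{K-1}]$. The martingale decomposition of the variance and Proposition 3.2 i) give

$$\operatorname{Var}f\le\frac2\beta\sum_{k<K}\mathbb E\|\nabla_{\xi_k}f_k\|_2^2 .$$

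Realise the finer layers $\xi_{k-1},\dots,\xi_0$ as in Section 4.1. For each value of the noise, they are jointly $C_M^K$-Lipschitz functions of $\xi_k$ in the Euclidean norm. Differentiating under the expectation gives $\mathbb E\|\nabla_{\xi_k}f_k\|_2^2\le C_M^{2K}\mathbb E\|\nabla f\|_2^2$. Finally, $K\le\log L$. ∎

**Proof of Theorem 1.1.** Choose $c_0$ so that all negligible errors are much smaller than $\varepsilon$. Below, "polynomial" refers to $L\beta/\varepsilon$.

The operators $h_k$ and $\Sigma_k$ are computed by Fourier transforms, so $\Phi_K$ and its gradient have polynomial cost. By the chain rule through the $K$ layers, $\Phi^\circ$ and its derivatives of order at most three are bounded by $L^{C_*}$. By Theorem 2.5 and Proposition A.1, the chain (7) samples $\pi_B^K$ to any inverse polynomial precision at polynomial cost.

The integrand in (6) is bounded by $L^{C_*}$, and $\mathsf m$ is the probability of a testable event. By Hoeffding's inequality, Step 2 of Algorithm 1 computes all weights within relative error $\varepsilon/10$, with probability at least $1-\varepsilon/10$, at polynomial cost.

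Extend $w$ by zero outside $\exp\mathbb B$, and normalise it to have Haar mean one. The box $\mathbb B$ has bounded dimension, and $S_K$ is $C_*$-Lipschitz on it. Hence $\bar w:=\sup w\le C_*\beta^{C_*}$. Suppose that $\mathsf J$ proposals and exact weights are used. By Jensen's inequality, the selected field lies in a set $\mathcal S$ with probability at least

$$\frac{\mathsf J}{\bar w+\mathsf J-1}\int_{\mathcal S}w .$$

The total variation error of this step is therefore at most $\bar w/\mathsf J$. With Theorem 2.4 this proves i). By Chebyshev's inequality, the average of the unnormalised weights also estimates $\int_{\mathbb B}w\,dB$ to relative precision $\varepsilon/4$.

For ii) it remains to estimate $I(\beta)=\beta S_K(0)$. The maps $\Psi_j$ and $J_j$ do not depend on $\beta$. So for $\beta'\ge\beta$,

$$I'(\beta')=\mathbb E_{\pi_0^K}\Big[W(e^{A_0})+\tfrac12\sum_j\big(\|\xi_j\|_2^2-\|\tau\xi_j\|_2^2\big)\Big],$$

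with the expectation taken at coupling $\beta'$. By (11), the second term has expectation at most $L^{C_*}e^{-c_*\beta'}$, and its integral over $\beta'\ge\beta$ is negligible. The first term is bounded by $CL^4$. Thus $I(\beta_1)-I(\beta)$ can be estimated within $\varepsilon/4$ by Monte Carlo, for any polynomially large $\beta_1$.

By (4), the Hessian of $\boldsymbol\xi\mapsto W(e^{A_0})$ at $\boldsymbol\xi=0$, $B=0$ is the identity. By (11), at coupling $\beta_1$ the measure $\pi_0^K$ gives mass at most $CL^4e^{-c_*\beta_1^{1/5}}$ to $\{\|\boldsymbol\xi\|_\infty>\beta_1^{-2/5}\}$. Taylor expansion on the complement gives

$$e^{-I(\beta_1)}=\big(1+O(L^{C_*}\beta_1^{-1/5})\big)\,(2\pi/\beta_1)^{\dim\boldsymbol\xi/2}\prod_{j<K}J_j(0,0).$$

Taking $\beta_1=(L\beta/\varepsilon)^{C_*}$ and applying Theorem 2.4 completes the proof. ∎

## Appendix A. A convergence bound for the Langevin chain

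The following standard estimate uses the Girsanov argument of Dalalyan [8].

**Proposition A.1.** *Let $\beta,\Xi\ge1$. Suppose that the measure $\pi\propto\exp(-\beta\|\xi\|_2^2/2-\beta\Phi^\circ)$ on $\mathbb R^D$ has Poincaré constant at most $\Xi/\beta$. Suppose also that $\Phi^\circ$, its gradient and its Hessian are bounded by $\Xi$. Then for $\gamma\le1$ and $t=i\gamma$, the chain (7) satisfies*

$$\|\mathcal L(\vartheta_i)-\pi\|_{TV}\le e^{\beta\Xi-t/\Xi}+C(\beta t\,\Xi^4D\gamma)^{1/2}.$$

*Proof.* The diffusion $d\xi=-(\xi+\nabla\Phi^\circ)\,dt+\sqrt{2/\beta}\,d\mathsf w$ has spectral gap at least $1/\Xi$. The initial law has density at most $e^{2\beta\Xi}$ with respect to $\pi$. This gives the first term.

The chain (7) solves the same equation with $\nabla\Phi^\circ$ frozen on each time step. That solution is a stationary Ornstein–Uhlenbeck process plus a $2\Xi$-Lipschitz path. Its increments within a step therefore have mean square at most $C(D\gamma/\beta+\Xi^2\gamma^2)$. By Girsanov's theorem, the relative entropy of the two path laws is at most $C\beta t\,\Xi^4D\gamma$. Pinsker's inequality gives the second term. ∎

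## Appendix B. Auxiliary results

### B.1 Proof of Lemma 2.1

On one block consider $(\eta,g)\mapsto(e^\eta)^g$, where $\eta$ is divergence free and $g=1$ at the marked site. Its derivative at $(0,1)$ is the bijection $(\eta,\phi)\mapsto\eta+d\phi$. These gauge transformations act freely, and the orbit of $1$ is the set of flat fields on the block. By the tubular neighbourhood theorem, the map parametrises a neighbourhood of that set. An axial gauge shows that $U$ lies within $C_MF(U)$ of the set.

After this gauge transformation, the links of a face are within $C_MF(U)$ of one another. The map $(\eta,Y)\mapsto(e^{\eta_e}Y)_e$, with $\sum_e\eta_e=0$, parametrises a neighbourhood of the diagonal of $G^{M^3}$ in the same way. The passage from $Y$ to $V_b$ is a two-sided translation.

By invariance of Haar measure, the Jacobians depend only on $\eta$ and are Ad-invariant. Moving a marked site only rotates $\eta_y$ and translates $g$ and $V$, so $\mathsf j$ is the same for all blocks. The bound on $F(V)$ follows from an axial gauge on four adjacent blocks. ∎

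### B.2 Proof of Lemma 2.2

Let $H$ be any operator with the properties in i). We average over blocks of arbitrary side $\ell\ge2$, and obtain constants independent of $\ell$.

Put $\partial_\mu(p)=e^{ip_\mu}-1$, $q_\mu(p)=\partial_\mu(\ell p)/(\ell\,\partial_\mu(p))$ and $q=\prod_\mu q_\mu$. Fix $\omega\in[-3\pi/2,3\pi/2]^4$, and let $p_l=(\omega+2\pi l)/\ell$ for $-\ell/2<l_\mu\le\ell/2$. The field $\ell^{-1}\sum_la_le^{ip_lx}$ has block average of amplitude $\sum_l\mathsf Q_la_l$ and energy $\sum_l\langle a_l,\mathsf H_la_l\rangle$ per block, where

$$\mathsf Q_l=q(p_l)\operatorname{diag}(q_\mu(p_l)),\qquad\mathsf H_l=\ell^2\widehat H(p_l).$$

The vector $\mathsf v_l=\ell\,\partial(p_l)$ satisfies $\mathsf H_l\mathsf v_l=0$ and $\mathsf Q_l\mathsf v_l=q(p_l)\partial(\omega)$. For $l\ne0$ we have $|\mathsf v_l|\asymp|l|$. Put $\mathsf G_l=(\mathsf H_l+\mathsf v_l\mathsf v_l^*)^{-1}$ for such $l$. Since $\widehat H$ vanishes to second order at zero, every $\omega$-derivative satisfies

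$$|\partial^\alpha\mathsf G_l|\le C_\alpha|l|^{-2},\qquad|\partial^\alpha\mathsf Q_l|\le C_\alpha\prod_\mu(1+|l_\mu|)^{-1}.$$

The matrices $\mathsf Q_0^{-1}$ and $\mathsf H_0$ have bounded derivatives. The same is therefore true of the non-negative matrices

$$\mathsf R=\sum_{l\ne0}\mathsf Q_l\mathsf G_l\mathsf Q_l^*,\qquad\mathsf H=(\mathsf Q_0^{-1})^*\mathsf H_0\mathsf Q_0^{-1}.$$

Both $\langle b,\mathsf Hb\rangle$ and the form of $d^*d$ at $\omega$ are comparable to $|\omega|^2\operatorname{dist}(b,\mathbb C\,\partial(\omega))^2$. Define

$$\mathsf H'=\mathsf H(1+\mathsf R\mathsf H)^{-1}=\mathsf H^{1/2}(1+\mathsf H^{1/2}\mathsf R\mathsf H^{1/2})^{-1}\mathsf H^{1/2}.$$

Then $\mathsf H'\asymp\mathsf H$. The inverse $(1+\mathsf R\mathsf H)^{-1}=1-\mathsf R\mathsf H'$ is bounded, and hence so are its derivatives. Set

$$\mathsf A_0=\mathsf Q_0^{-1}(1+\mathsf R\mathsf H)^{-1},\qquad\mathsf A_l=\mathsf G_l\mathsf Q_l^*\mathsf H'\quad(l\ne0).$$

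We have $\sum_l\mathsf Q_l\mathsf A_l=1$. We also have $\mathsf H_l\mathsf A_l=\mathsf Q_l^*\mathsf H'$ for all $l$, because the range of $\mathsf Q_l^*\mathsf H'$ is orthogonal to $\mathsf v_l$. These are the Lagrange equations. So $a_l=\mathsf A_lb$ is a minimiser with block average $b$, and the minimum is $\langle b,\mathsf H'b\rangle$.

The $k$-fold composition of $Q$ is the averaging operator for $\ell=M^k$. Taking $H=d^*d$ and this $\ell$ proves i), uniformly in $k$ and $M$.

Now take $H=H_k$ and $\ell=M$. Choose a smooth $\theta\ge0$, supported in $(-3\pi/2,3\pi/2)^4$, whose $2\pi\mathbb Z^4$-translates sum to one. For $\kappa\in\mathbb R^4/2\pi M\mathbb Z^4$ define

$$\hat h(\kappa)=\sum_l\theta(\kappa-2\pi l)\mathsf A_l(\kappa-2\pi l),\qquad h_k((x,\cdot),(y,\cdot))=\frac1M\int\hat h(\kappa)e^{i\kappa(x/M-y)}\frac{d\kappa}{(2\pi)^4}.$$

Convex combinations of minimisers are minimisers. We may thus replace $\hat h(\kappa)$ by its average with $\overline{\hat h(-\kappa)}$, which makes $h_k$ real. The preceding bounds give

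$$|\partial^\alpha\hat h(\kappa)|\le C_\alpha(1+|\kappa|)^{-2}\prod_\mu(1+|\kappa_\mu|)^{-1}.$$

The right side remains integrable after multiplication by $1+|\kappa|$. A lattice difference in $x$ produces a factor of size at most $|\kappa|/M$. Integration by parts therefore proves ii).

Finally, the symbol of $h_k^*Eh_k$ at $\omega$ is

$$\sum_{\kappa\equiv\omega\ (\mathrm{mod}\ 2\pi)}\hat h(\kappa)^*M^2\widehat E(\kappa/M)\hat h(\kappa).$$

Under the hypothesis of iii), each of its derivatives is bounded by $CM^{-2}\sum_\kappa\prod_\mu(1+|\kappa_\mu|)^{-2}\le CM^{-2}$. This proves iii). ∎

## References

[1] D. Bakry, I. Gentil, M. Ledoux. *Analysis and Geometry of Markov Diffusion Operators.* Springer, 2014.

[2] T. Bałaban. Propagators and renormalization transformations for lattice gauge theories I. *Comm. Math. Phys.* 95, 1984.

[3] T. Bałaban. Renormalization group approach to lattice gauge field theories I. *Comm. Math. Phys.* 109, 1987; Large field renormalization I, II. *Comm. Math. Phys.* 122, 1989.

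[4] R. Bauerschmidt, T. Bodineau, B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. *Probab. Surv.* 21, 2024.

[5] P. Bourgade, L. Erdős, H.-T. Yau. Bulk universality of general β-ensembles with non-convex potential. *J. Math. Phys.* 53, 2012.

[6] S. Chatterjee. The leading term of the Yang–Mills free energy. *J. Funct. Anal.* 271, 2016.

[7] M. Creutz. Monte Carlo study of quantized SU(2) gauge theory. *Phys. Rev. D* 21, 1980.

[8] A. S. Dalalyan. Theoretical guarantees for approximate sampling from smooth and log-concave densities. *J. R. Stat. Soc. B* 79, 2017.

[9] W. Dybalski, A. Stottmeister, Y. Tanimoto. Towards an understanding of the Yang–Mills existence and mass gap problem. arXiv:2612.00046.

[10] M. G. Endres, R. C. Brower, W. Detmold, K. Orginos, A. V. Pochinsky. Multiscale Monte Carlo equilibration: pure Yang–Mills theory. arXiv:1510.04675.

[11] J. Fröhlich, R. Israel, E. H. Lieb, B. Simon. Phase transitions and reflection positivity I. *Comm. Math. Phys.* 62, 1978.

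[12] K. Gawędzki, A. Kupiainen. A rigorous block spin approach to massless lattice theories. *Comm. Math. Phys.* 77, 1980.

[13] J. Goodman, A. D. Sokal. Multigrid Monte Carlo method. Conceptual foundations. *Phys. Rev. D* 40, 1989.

[14] F. Guth, E. Lempereur, J. Bruna, S. Mallat. Conditionally strongly log-concave generative models. *ICML*, 2023.

[15] B. Helffer, J. Sjöstrand. On the correlation for Kac-like models in the convex case. *J. Stat. Phys.* 74, 1994.

[16] T. Helmuth, W. Perkins, G. Regts. Algorithmic Pirogov–Sinai theory. *Probab. Theory Related Fields* 176, 2020.

[17] M. Lüscher. Trivializing maps, the Wilson flow and the HMC algorithm. *Comm. Math. Phys.* 293, 2010.

[18] A. Malacan. Slow and rapid mixing in $\mathbb Z_2$ hyperlattice gauge theory. arXiv:2611.19051.

[19] T. Marchand, M. Ozawa, G. Biroli, S. Mallat. Wavelet conditional renormalization group. arXiv:2207.04941.

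[20] R. Nickl, S. Wang. On polynomial-time computation of high-dimensional posterior measures by Langevin-type algorithms. *J. Eur. Math. Soc.* 26, 2024.

[21] K. Osterwalder, E. Seiler. Gauge field theories on a lattice. *Ann. Physics* 110, 1978.

[22] J. Piazza, H. Shen. Log-Sobolev inequality for 2D SU(N) lattice gauge theory at all couplings. arXiv:2610.35286.

[23] S. Schaefer, R. Sommer, F. Virotta. Critical slowing down and error analysis in lattice QCD simulations. *Nucl. Phys. B* 845, 2011.

[24] H. Shen, R. Zhu, X. Zhu. A stochastic analysis approach to lattice Yang–Mills at strong coupling. *Comm. Math. Phys.* 400, 2023.

[25] C. Stahl, B. Placke, V. Khemani, Y. Li. Slow mixing and emergent one-form symmetries in three-dimensional $\mathbb Z_2$ gauge theory. arXiv:2601.06010.

[26] R. Tevzadze. Solvability of backward stochastic differential equations with quadratic growth. *Stochastic Process. Appl.* 118, 2008.

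[27] K. G. Wilson. Confinement of quarks. *Phys. Rev. D* 10, 1974.
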